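\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbf L}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}
\title[Analytic Allard regularity]{Analytic Allard Regularity for All Level Sets of the Abelian Yang--Mills--Higgs Equation}
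\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Allard theorem for critical points of the self-dual Abelian Yang--Mills--Higgs energy in $\R^{n+2}$, with real-analytic estimates that are uniform both in $\e$ and in the level. In any Coulomb gauge with an $L^1$ bound on the connection, the level sets of the Higgs field foliate a region of fixed size by graphs that extend holomorphically to a common complex ball. Levels exponentially close to the unit circle are included. The nodal set has mean curvature $O(\e^2)$ on the same complex ball. The density may be any constant below $4\pi$, provided that for $n\geq3$ the solution is also flat or has almost unit density. Examples show that $4\pi$ is sharp and that some such proviso is needed for every $n\geq 3$. This improves the theorem of Nguyen and Wang, which gives $C^{2,\alpha}$ bounds at almost unit density for levels away from the unit circle.
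\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the level sets of critical points of the Abelian Yang--Mills--Higgs (YMH) energy
\begin{equation}\label{energy}
E_\e(\Omega)=\int_\Omega e_\e,\qquad e_\e=|\nabla^Au|^2+\e^2|F_A|^2+\frac{(1-|u|^2)^2}{4\e^2}.
\end{equation}
Here $\Omega\subset\R^{n+2}$, $u:\Omega\to\C$, $A$ is a real one-form, $\nabla^A=d-\imath A$ and $F_A=dA$. As $\e\to0$ the energy concentrates on a minimal submanifold of codimension two. Allard's theorem \cite{Allard} makes this limit real analytic near points of multiplicity one. We show that the level sets of $u$ already have this regularity, with constants independent of $\e$.

The model for the theory is the Allen--Cahn equation. Its energy measures converge to stationary varifolds \cite{HT}. Wang \cite{Wang} proved an Allard theorem with uniform $C^{1,\alpha}$ estimates for the intermediate layers, and Wang--Wei \cite{WW} obtained $C^{2,\alpha}$ estimates. Mantoulidis \cite{Man} expanded multiplicity-one layers to order $\e^2$.

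For \eqref{energy}, convergence to stationary integral varifolds is due to Pigati--Stern \cite{PS}. Solutions concentrating on a prescribed minimal submanifold were built by Badran--del Pino \cite{BdP} and De Philippis--Pigati \cite{DP}. De Philippis--Halavati--Pigati \cite{DHP} proved excess decay at almost unit density. Stable solutions are studied in \cite{Bad,BGH}.

The closest earlier result is that of Nguyen--Wang \cite[Theorem 1.4]{NW}. They assume that the density is at most $2\pi+\tau_0$, that $d^\star A=0$, and that $A(\nu)=0$ on the boundary of the ball. They conclude that the levels $\{u=t\}$ with $|t|\leq1-b$ are $C^{2,\alpha}$ graphs, with bounds depending on $\alpha<1$ and $b>0$. They also bound the mean curvature of the nodal set by $C\e$. These levels fill only a tube of width $O(\e)$. Our main theorem removes the restrictions on the order of differentiation and on the level, and reaches the optimal density.

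Write $x=(y,x^\perp)\in\R^n\times\R^2$ and $\mathcal C_r=B_r^n\times B_r^2$. Let $\BB_r$ be the ball of radius $r$ in $\C^n$.

\begin{theorem}\label{main}
Given $n\geq1$, $\delta\in(0,1)$ and $\Lambda>0$, there are $\tau_0,\e_0,r,C>0$ with the following property. Let $(u,A)$ be a smooth critical point of $E_\e$ in $B_1\subset\R^{n+2}$ with $\e\leq\e_0$ and
\[
|u(0)|\leq1-\delta,\qquad \mathcal D:=\frac{E_\e(B_1)}{|B_1^n|}\leq4\pi-\delta .
\]
If $n\geq3$, assume also that
\begin{equation}\label{extra}
\mathcal D\leq2\pi+\tau_0\qquad\text{or}\qquad\int_{B_1}\dist(x,P)^2e_\e\leq\tau_0\ \text{ for some $n$-plane }P.
\end{equation}
Then the following hold after a rotation.
\begin{enumerate}[\rm(i)]
\item The set $\{u=0\}\cap\mathcal C_r$ is the graph of a function $f^0$ over $B_r^n$. This function and the mean curvature vector $H$ of its graph extend holomorphically to $\BB_{2r}$, where
\[
|f^0|\leq C,\qquad |H|\leq C\e^2 .
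\]
\item Suppose that $d^\star A=0$ and $\|A\|_{L^1(B_1)}\leq\Lambda$. For each $y\in B_r^n$, the map $u(y,\cdot)$ is a diffeomorphism of $B_r^2$ onto a subset of the open unit disc containing $\{|t|\leq1-e^{-1/(C\e)}\}$. For \emph{every} $t\in u(\mathcal C_r)$, the set $\{u=t\}$ coincides in $\mathcal C_r$ with the graph of a function $f^t:B_r^n\to\R^2$. This function extends holomorphically to $\BB_{2r}$, where
\[
|f^t|\leq C,\qquad |f^t-f^0|\leq C\e\big(1+|\log(1-|t|)|\big).
\]
\end{enumerate}
\end{theorem}

By Cauchy's estimates, for all multi-indices $\alpha$ and all levels $t$,
\[
\sup_{B_r^n}|\partial^\alpha f^t|\leq C^{|\alpha|+1}\alpha!,\qquad \sup_{B_r^n}|\partial^\alpha H|\leq \e^2C^{|\alpha|+1}\alpha! .
\]
The Coulomb--Neumann condition implies an $L^1$ bound on $A$ \cite[Lemma 9.1]{NW}. Thus the hypotheses of \cite[Theorem 1.4]{NW} imply ours after a dilation. The next result shows that the hypotheses are needed.

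\begin{theorem}\label{sharp}
\begin{enumerate}[\rm(a)]
\item For every $n$, Theorem \ref{main}{\rm(i)} fails if $4\pi-\delta$ is replaced by $4\pi$.
\item For every $n\geq3$ there are critical points with $\e\to0$, $u(0)=0$ and $\mathcal D\leq\pi^2+o(1)$ whose nodal sets do not lie in any $n$-dimensional $C^1$ submanifold near $0$. Hence \eqref{extra} cannot be omitted.
\item Theorem \ref{main}{\rm(ii)} fails without a bound on $A$.
\end{enumerate}
\end{theorem}

The density argument also sharpens the rigidity theorem of \cite{DHP} in low dimensions. An analogous change of threshold with the dimension occurs for the Allen--Cahn equation \cite{Farina}.

\begin{corollary}\label{entire}
An entire critical point in $\R^3$ or $\R^4$ with $\lim_{R\to\infty}E_\e(B_R)/|B_R^n|<4\pi$ is a vacuum or a planar vortex of degree $\pm1$.
\end{corollary}

We work only with the Euclidean metric. For $n\geq3$ we do not determine the best $\tau_0$ in the first alternative of \eqref{extra}. The proof allows any $\tau_0<2\pi(\theta_n-1)$, where $\theta_n>1$ is the infimum of the densities of stationary integral $n$-cones in $\R^{n+2}$ other than planes of multiplicity one.

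We now describe the proof. From \cite{NW} we use the rigidity theorem for entire solutions, but not the $C^{2,\alpha}$ estimates. As in \cite{Stuart,BdP,NW}, we write the solution as a vortex centred on a graph, plus a gauge-fixed perturbation $\Phi$. We use vertical fibres and derive the equation of the graph from the stress-energy tensor. The resulting system is polynomial in the slope, $\Phi$ and $\e D_y\Phi$. It satisfies a Caccioppoli inequality uniformly in $\e$, so the method of Morrey--Nirenberg \cite{MN} gives a fixed radius of analyticity.

For the nonzero levels we control phase and modulus separately, by deforming contours in potential integrals as in Hopf \cite{Hopf}. A cancellation shows that the phase is harmonic up to $o(1)$. For the modulus we prove that
\[
1-|u|^2=(\rho/\e)^{-1/2}e^{-\rho/\e+O(1)}
\]
in a \emph{complex} neighbourhood, where $\rho\gg\e$ is the distance to the centre graph. This estimate makes the bounds independent of $t$.

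Section \ref{prelim} collects the tools. Sections \ref{approx} and \ref{improved} treat solutions whose nodal set is a graph of small slope. Section \ref{curv} reduces the general case to this one. Section \ref{levels} completes the proof of Theorem \ref{main}, and Section \ref{examples} proves Theorem \ref{sharp}.

\section{Preliminaries and notations}\label{prelim}

\subsection{Variational equations and compactness}
A \emph{solution} is a smooth pair satisfying
\begin{equation}\label{ymh}
(\nabla^A)^\star\nabla^Au=\frac{1-|u|^2}{2\e^2}\,u,\qquad \e^2d^\star F_A=\langle\nabla^Au,\imath u\rangle .
\end{equation}
Its \emph{rescaling} about $x_0$ is $(u(x_0+\e X),\e A(x_0+\e X))$, which solves \eqref{ymh} with $\e=1$. The function $v=1-|u|^2$ satisfies
\begin{equation}\label{veq}
(-\e^2\Delta+1)v=S:=v^2+2\e^2|\nabla^Au|^2 .
\end{equation}
The tensor $T_{ab}=e_\e\delta_{ab}-2\langle\nabla^A_au,\nabla^A_bu\rangle-2\e^2F_{ac}F_{bc}$ is divergence free. Put $\mathcal D(x,s)=E_\e(B_s(x))/|B_s^n|$. We quote three results. The first two concern solutions in an open set $\Omega$ with bounded energy and $\e\to0$.

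\begin{enumerate}[(F1)]
\item On each compact $K\subset\Omega$ we have $|u|^2\leq1+Ce^{-c/\e}$ and $\e|F_A|\leq v/(2\e)+C$. Moreover $\mathcal D(x,s)^{1/2}\leq\mathcal D(x,s')^{1/2}+Cs'$ for $x\in K$ and $s\leq s'\leq c$. Rescalings about points of $K$ subconverge smoothly, modulo gauge, to entire solutions.
\item The measures $e_\e\,dx$ subconverge to $2\pi\|V\|$, where $V$ is a stationary integral $n$-varifold in $\Omega$. For $b>0$, limit points in $\Omega$ of the sets $\{|u|\leq1-b\}$ lie in its support.
\item An entire solution with $\lim_{s\to\infty}\mathcal D(0,s)\leq2\pi$ is, modulo gauge, the vacuum $(1,0)$ or a planar vortex of degree $\pm1$.
\end{enumerate}
Statements (F1) and (F2) are the interior form of the results of \cite{PS}. For the localisation see \cite[Remark 4.2]{DHP}, \cite[Section 2.1]{BGH} and \cite[Appendix A]{NW}. Statement (F3) is \cite[Theorem 1.2]{NW}; for $n\leq2$ it is \cite[Theorem 1.9]{DHP}.

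\subsection{Two dimensional solutions}
Let $U_0=(u_0,A_0)=(|u_0|e^{\imath\theta},a_0(|\zeta|)\,d\theta)$ be the degree-one vortex on $\R^2$, with $\e=1$ \cite{JT}. Its energy is $2\pi$ and $0\leq a_0\leq1$. The radial derivative of $|u_0|$ is positive, and $1-|u_0|^2=e^{-(1+o(1))|\zeta|}$ at infinity. A \emph{planar vortex} is the pullback of $U_0$ by an affine orthogonal projection. By the Bogomolny equations, its tensor $T$ is $e_1$ times the projection onto its axis.

The gauge modes and translation modes are
\[
\Theta\vartheta=(\imath u_0\vartheta,d\vartheta),\qquad Z_\beta=(\nabla^{A_0}_\beta u_0,\iota_{\partial_\beta}F_{A_0}),\quad\beta=1,2 .
\]
They satisfy $\Theta^\star Z_\beta=0$. Let $L$ be the linearised planar operator plus $\Theta\Theta^\star$. It is a covariant Laplacian plus a bounded symmetric potential. It is nonnegative, its kernel is spanned by $Z_1,Z_2$, and $0$ is isolated in its spectrum \cite{Stuart,GS}.

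We use pairs $\Phi=(\phi,\omega)$ with $\omega=\omega_\beta d\zeta^\beta+\omega_jdY^j$, where $1\leq j\leq n$. Put $\Phi^\perp=(\phi,\omega_\beta d\zeta^\beta)$. Let $\LL$ act as $L$ on $\Phi^\perp$ and as $\Theta^\star\Theta=-\Delta_\zeta+|u_0|^2$ on each $\omega_j$. If $0\leq\chi\leq1$ equals one on a sufficiently large disc, then
\begin{equation}\label{coercive}
\langle\LL\Phi,\Phi\rangle\geq c\|\Phi\|_{H^1(\R^2)}^2\quad\text{whenever }\Phi\perp\chi Z_1,\chi Z_2 .
\end{equation}

\subsection{Holomorphic extensions}
We regard $u$ as $\R^2$-valued, with $\imath$ the rotation by a right angle, and extend real components holomorphically. The imaginary unit of this extension is written $i$. For a complex vector, $a^2=a\cdot a$ is bilinear. Expressions such as $v$ and $S$ are extended as polynomials. The letter $\kappa$ denotes a small dimensional constant, which is decreased finitely many times.

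We use the classical theorem that a solution of an analytic elliptic system, bounded in $C^3$ on a ball, extends to a complex neighbourhood of the centre. The size of the neighbourhood and the bound on it depend only on these data \cite{Morrey}. In particular $U_0$ is bounded and holomorphic on $\{|\Im\zeta|<\kappa\}$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{cross}
\begin{enumerate}[\rm(a)]
\item Let $F$ be holomorphic on the unit polydisc with $|F|\leq1$, and with $|F|\leq b\leq1$ at real points. For each $\lambda<1$, we have $|F|\leq b^\lambda$ on a concentric polydisc depending only on $\lambda$ and the dimension.
\item Let $F(y,z)$ be continuous on $[-1,1]^n\times[-1,1]^2$. Suppose that $y\mapsto F(y,\cdot)\in L^2$ extends holomorphically to a fixed complex neighbourhood of $[-1,1]^n$. Suppose that each $F(y,\cdot)$, $y$ real, extends holomorphically to a fixed complex neighbourhood of $[-1,1]^2$. If both extensions are bounded by $1$, then $F$ is jointly holomorphic and bounded by $C$ on a fixed neighbourhood of the cube.
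\end{enumerate}
\end{lemma}

In the next lemma $\HH_r,\mathcal K_r$, $1\leq r\leq2$, are Hilbert spaces with restriction maps, from larger to smaller $r$, of norm at most one. We write $\|\cdot\|_{k,r}$ for the norm of $H^k(B_r^m;\HH_r)$ or $H^k(B_r^m;\mathcal K_r)$.

\begin{lemma}\label{majorant}
Given $m$ and $K$ there are $\delta,\kappa,C>0$ such that the following holds. Let $\NN=\sum_{k\geq0}\NN_k$ be a power series from $\HH_r$ to $\mathcal K_r$, compatible with restriction. Assume that its multilinear terms satisfy $\|\NN_1\|\leq\delta$ and $\|\NN_k\|\leq K^k$ for $k\geq2$. Let $\xi:\overline B{}^m_2\to\HH_2$ be smooth with $\sup\|\xi\|\leq\delta$. Suppose that
\begin{equation}\label{cacc}
\|\partial^\alpha\xi\|_{0,r}\leq K\|\partial^\alpha\NN(\xi)\|_{0,r'}+\frac K{r'-r}\|\partial^{\alpha-e_j}\xi\|_{0,r'}
\end{equation}
whenever $\alpha_j\geq1$ and $1\leq r<r'\leq2$. Then $\xi$ extends holomorphically to the complex ball of radius $\kappa$, with $\HH_1$-norm at most $C\sup\|\xi\|$.
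\end{lemma}

\subsection{Estimates away from the nodal set}
Where $u\neq0$, put $\sigma=\log|u|$, $q=d\arg u-A$ and $W=(\sigma,q)$. These are gauge invariant.

\begin{lemma}\label{vacuum}
There are $\delta_0,d_0>0$ such that, if a solution with $\e=1$ satisfies $|W|+|\nabla W|\leq\delta_0$ on $B_d$ with $d\geq2$, then $|\nabla^kW(0)|\leq C_ke^{-15d/16}$ for all $k$. If $d\geq d_0$, then $W$ is holomorphic and $O(e^{-d/4})$ on the complex ball of radius $\kappa d$.
\end{lemma}

\begin{proof}
The second equation of \eqref{ymh} gives $d^\star dq=-e^{2\sigma}q$, hence $d^\star q=2\,d\sigma\cdot q$. Therefore
\begin{equation}\label{Weq}
\begin{aligned}
(-\Delta+1)\sigma&=|d\sigma|^2-|q|^2-\tfrac12(e^{2\sigma}-1-2\sigma),\\
(-\Delta+1)q&=(1-e^{2\sigma})q+2\,d(d\sigma\cdot q).
\end{aligned}
\end{equation}
Test with $\varrho^2W$, where $\varrho$ is $e^{-31|X|/32}$ cut off between the radii $d-1$ and $d$. For small $\delta_0$ the nonlinear terms are absorbed, and $\|W\|_{H^1(B_1)}\leq Cd^{n+2}e^{-31d/32}$. Interior estimates bound all derivatives of $W$, so interpolation gives the first assertion.

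It follows that $|W|+|\nabla W|\leq Ce^{-d/4}$ on $B_{d/2}$. Dilate this ball to $B_2$, and put $\e'=4/d$ and $\xi=(W,\e'DW)$. Then \eqref{Weq} reads $(-\e'^2\Delta+1)W=N_0(\xi)+\e'\partial_aN_a(\xi)$, with $N_0,N_a$ entire and vanishing to second order. Apply $\partial^\alpha$ and test with $\partial^\alpha W$ times the square of a cutoff. The cutoff costs $C(r'-r)^{-1}\|\e'\partial^\alpha W\|_{L^2}$, which gives \eqref{cacc}. Lemma \ref{majorant} completes the proof.
\end{proof}

\section{Approximate solutions}\label{approx}

Let $P_0=\R^n\times\{0\}$. A solution in $B_{10}$ is \emph{$\eta$-flat} if $\e\leq\eta$ and
\[
\Big|\int\psi\,e_\e-2\pi\int_{P_0}\psi\Big|\leq\eta
\]
for every $1$-Lipschitz $\psi$ vanishing outside $B_{10}$. For such solutions, $o(1)$ denotes a quantity that tends to zero with $\eta$, uniformly in the solution. We take $\eta$ small, and write $M=\{u=0\}$ and $\II$ for its second fundamental form.

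\begin{lemma}\label{micro}
An $\eta$-flat solution has the following properties.
\begin{enumerate}[\rm(a)]
\item $\mathcal D(x,s)\leq2\pi+o(1)$ whenever $B_s(x)\subset B_9$.
\item For fixed $k,R$, the rescaling about any $x\in\overline B_8$ is $o(1)$-close in $C^k(B_R)$, modulo gauge, to the vacuum or a planar vortex. Thus $M$ is smooth in $\overline B_8$, with $\e|\II|=o(1)$.
\item There is $R_0(n)$ such that the rescaled fields satisfy $|W|+|\nabla W|\leq\delta_0$ at points of $B_8$ whose distance from $M$ is at least $R_0\e$.
\item In $B_7$, each of $M$ and $P_0$ lies within distance $o(1)$ of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Flatness gives (a) for $s\geq s_1$, for any fixed $s_1$. For $s<s_1$ use (F1), and let $\eta\to0$ and then $s_1\to0$. Part (b) follows from (a), (F1) and (F3). The zeros of a planar vortex are nondegenerate and so persist under small perturbations. Hence at the points in (c) the model in (b) is the vacuum or has its axis at distance at least $R_0/2$, which gives (c). Finally, limits of points of $M$ lie in $P_0$ by (F2). A fixed ball missing $M$ carries energy $o(1)$ in its interior by (c) and Lemma \ref{vacuum}. This gives (d).
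\end{proof}

We call an $\eta$-flat solution \emph{graphical} if $M\cap\mathcal C_4$ is the graph of a function $f^0$ on $B_4^n$ with $|f^0|+|Df^0|\leq\eta$. In this section and the next, all solutions are $\eta$-flat and graphical. After reflecting $x^\perp$ and $y_1$ if necessary, the degree in each fibre is $+1$.

\subsection{Centring and gauge fixing}
Fix a nonzero radial function $\psi\geq0$ in $C_c^\infty(B_1^2)$.

\begin{proposition}\label{gauge}
There are a smooth function $h$ on $B_3^n$, with $h-f^0=o(\e)$ and $Dh=o(1)$, and a gauge with the following properties. In the coordinates $y=\e Y$, $x^\perp=h(y)+\e\zeta$, the solution equals $U_0(\zeta)+\Phi$ for $|y|\leq2$ and $|\e\zeta|\leq2$. The perturbation $\Phi=(\phi,\omega)$ satisfies
\begin{gather}
|\nabla^k\Phi|\leq o(1)e^{-|\zeta|/6}\quad\text{for each fixed }k,\label{small}\\
d^\star\omega+\langle\imath u_0,\phi\rangle=0,\qquad \int\psi(\zeta)\,\zeta\,|u_0+\phi|^2\,d\zeta=0\quad\text{for each }y.\label{constraints}
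\end{gather}
Here $\nabla$ and $d^\star$ refer to the flat metric in $(Y,\zeta)$.
\end{proposition}

\begin{proof}
The map $a\mapsto\int\psi\,\zeta\,|u_0(a+\zeta)|^2d\zeta$ vanishes at $0$, and its differential there is $c_1I$ with $c_1>0$. By Lemma \ref{micro}(b) and the implicit function theorem, the second condition in \eqref{constraints}, which is gauge invariant, determines $h$. It also gives $h-f^0=o(\e)$ and $\e^{k-1}D^kh=o(1)$ for each $k\geq1$.

We next construct a gauge in which $\Phi$ is small. On $\{|\zeta|>1\}$ choose the gauge with $u=|u|e^{\imath\theta}$. There $\Phi$ is determined by the difference of the fields $W$ of the two pairs. Lemmas \ref{micro} and \ref{vacuum} therefore give $|\nabla^k\Phi|\leq o(1)e^{-|\zeta|/4}$. Cover $\{|\zeta|<3\}$ by sets $B_2^n(Y_l)\times B_3^2$ with bounded overlap. On each, Lemma \ref{micro}(b) gives a gauge with $\Phi=o(1)$ in $C^k$.

On an overlap, a transition function $e^{\imath\vartheta}$ satisfies $d\vartheta=o(1)$ and $(e^{\imath\vartheta}-1)u_0=o(1)$. It thus has a logarithm $\vartheta$ that is $o(1)$ in $C^k$. These logarithms form a real cocycle, because their cyclic sums are small multiples of $2\pi$. A partition of unity now gives one gauge with $|\nabla^k\Phi|\leq o(1)e^{-|\zeta|/4}$ for $|y|,|\e\zeta|<3$.

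A further transformation $e^{\imath\vartheta}$ achieves the first condition in \eqref{constraints} if
\begin{equation}\label{gaugeeq}
(-\Delta+|u_0|^2)\vartheta=|u_0|^2(\vartheta-\sin\vartheta)-\langle\imath u_0,e^{\imath\vartheta}\phi\rangle-d^\star\omega .
\end{equation}
Put $v_0=1-|u_0|^2$ and $\Psi=v_0^{1/5}$. By \eqref{veq},
\[
(-\Delta+|u_0|^2)\Psi\geq\Big(\frac45|u_0|^2+\frac{2|\nabla^{A_0}u_0|^2}{5v_0}\Big)\Psi\geq c\Psi,
\]
and $ce^{-|\zeta|/4}\leq\Psi\leq Ce^{-|\zeta|/6}$. By the maximum principle, the Dirichlet inverse of $-\Delta+|u_0|^2$ is bounded in the norm $\sup|\vartheta|/\Psi$. The contraction principle solves \eqref{gaugeeq} with $|\vartheta|\leq o(1)\Psi$. Interior estimates give \eqref{small}.
\end{proof}

\subsection{Equation for the perturbation}
Put $p=Dh$. For $1\leq r\leq2$ we regard
\[
\xi(y)=(p,\Phi,\e D_y\Phi)(y,\cdot)\quad\text{as an element of}\quad\HH_r=\R^{2n}\times H^1(B^2_{r/\e})\times L^2(B^2_{r/\e}).
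\]
By \eqref{small}, $\sup_y\|\xi\|_{\HH_2}=o(1)$. Let $\chi(\zeta)=\chi_0(\e\zeta)$, where $\chi_0$ is a radial cutoff equal to one on $B^2_{1/4}$ and supported in $B^2_{1/2}$. By rotational symmetry $\langle\chi Z_\beta,Z_\gamma\rangle=c_\chi\delta_{\beta\gamma}$. Define
\[
k^\beta(\Phi)=c_\chi^{-1}\langle\chi Z_\beta,\Phi^\perp\rangle,\qquad \ell(\Phi)=2\int\psi\,\zeta\,\langle u_0,\phi\rangle\,d\zeta .
\]
Then $\ell(Z_\beta)=c_1e_\beta$. We call a map \emph{admissible} if it is a polynomial on $\HH_r$ whose degree and homogeneous parts are bounded uniformly in $\e$ and $r$, and whose linear part has norm $o(1)$.

\begin{lemma}\label{system}
There are admissible maps $N_0$ with values in $H^{-1}(B^2_{r/\e})$, $N_j$ with values in $L^2(B^2_{r/\e})$, and $M_0,M_j,K_0,K_j$ with values in $\R^2$, such that
\begin{align}
(-\e^2\Delta_y+\LL)\Phi+\e(\Delta_yh^\beta)Z_\beta&=\e\partial_{y_j}N_j(\xi)+N_0(\xi),\label{L1}\\
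\Delta_y\big(h-\e k(\Phi)\big)&=\partial_{y_j}M_j(\xi)+M_0(\xi),\label{L2}\\
\ell(\Phi)=K_0(\xi),\qquad\ell(\e\partial_{y_j}\Phi)&=K_j(\xi).\label{L3}
\end{align}
\end{lemma}

\begin{proof}
The rescaled Euclidean coordinate frame is $e_j=\partial_{Y_j}-p_j^\beta\partial_\beta$ together with $\partial_\beta=\partial_{\zeta^\beta}$. The volume element is $dY\,d\zeta$. The energy density is the sum of the squares of $v/2$ and of the components of $\nabla^Au$ and $F_A$ in this frame. Since $H^1\subset L^4$ in dimension two, each of these is a bounded polynomial map from $\HH_r$ to $L^2$. Up to terms at least quadratic in $\xi$,
\begin{equation}\label{frame}
\big(\nabla^A_{e_j}u,\,F_A(e_j,\partial_\gamma)d\zeta^\gamma\big)=\partial_{Y_j}\Phi^\perp-\Theta\omega_j-p_j^\beta Z_\beta,\qquad F_A(e_j,e_l)=\partial_{Y_j}\omega_l-\partial_{Y_l}\omega_j .
\end{equation}
The quadratic part of the energy is thus the planar Hessian plus the squares of \eqref{frame}. The gauge condition reads $\partial_{Y_j}\omega_j=\Theta^\star\Phi^\perp$. Using it and $\Theta^\star Z_\beta=0$, the linear part of the Euler--Lagrange equation for $\Phi$ becomes the left side of \eqref{L1}. The maps $N_0,N_j$ are, up to constants, the nonlinear parts of the derivatives of $\int e_1\,d\zeta$ with respect to $\Phi$ and $\e\partial_{y_j}\Phi$. Hence they are admissible.

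In these coordinates $\Div T=0$ gives $\partial_{Y_j}T_{\beta j}+\partial_\gamma(T_{\beta\gamma}-p_j^\gamma T_{\beta j})=0$. Therefore
\begin{equation}\label{conserve}
\partial_{y_j}\int\chi T_{\beta j}\,d\zeta=\int(\partial_\gamma\chi_0)(\e\zeta)\,(T_{\beta\gamma}-p_j^\gamma T_{\beta j})\,d\zeta .
\end{equation}
The tensor $T$ is quadratic in $(v,\nabla^Au,F_A)$, and the values of these fields for $U_0$ are $O(e^{-c/\e})$ on the support of $d\chi$. So the right side is admissible. By \eqref{frame}, the linear part of $T_{\beta j}$ is $-2\langle Z_\beta,\partial_{Y_j}\Phi^\perp-\Theta\omega_j-p_j^\gamma Z_\gamma\rangle$. Since $\Theta^\star(\chi Z_\beta)=O(e^{-c/\e})$, the integral on the left of \eqref{conserve} is $2c_\chi\partial_{y_j}(h^\beta-\e k^\beta)$ plus an admissible map. This proves \eqref{L2}.

Finally, the centring condition gives $\ell(\Phi)=-\int\psi\zeta|\phi|^2$. Applying $\e\partial_{y_j}$ completes \eqref{L3}.
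\end{proof}

\section{Improved regularity for the transition layers}\label{improved}

\subsection{Analytic bounds for $h$ and $\Phi$}

\begin{proposition}\label{analytic}
The functions $h$, $f^0$ and $\Phi$ extend holomorphically to
\[
\{y\in\BB_\kappa,\ |\Re\zeta|<3/(4\e),\ |\Im\zeta|<\kappa\}.
\]
There $h=o(1)$, $f^0-h=o(\e)$ and $|\Phi|\leq o(1)e^{-c|\zeta|}$.
\end{proposition}

\begin{proof}
\textbf{Claim.} Let $(h,\Phi)$ be any smooth solution of the linear system \eqref{L1}--\eqref{L3} with given right sides $\NN=(N,M,K)$. Then, for $1\leq r<r'\leq2$,
\begin{equation}\label{linear}
\|\xi\|_{0,r}\leq C\|\NN\|_{0,r'}+\frac C{r'-r}\Big(\|h\|_{L^2(B^n_{r'})}+\e\|\Phi\|_{L^2(B^n_{r'}\times B^2_{r'/\e})}\Big).
\end{equation}

To prove this, let $\mathcal R$ be the right side of \eqref{linear} with $C=1$, and let $r''=(r+r')/2$. Put $\tilde h=h-\e k$ and $\tilde\Phi=\Phi-k^\beta Z_\beta$, where $k=k(\Phi)$. Caccioppoli's inequality for \eqref{L2} gives $\|D\tilde h\|_{L^2(B^n_{r''})}\leq C\mathcal R$. Equation \eqref{L1} becomes
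\[
(-\e^2\Delta_y+\LL)\tilde\Phi=\e\partial_{y_j}\big(N_j-(\partial_{y_j}\tilde h^\beta)Z_\beta\big)+N_0 .
\]
Let $\varrho=\varrho_1(y)\varrho_2(\e\zeta)$, where $\varrho_1,\varrho_2$ cut off between the radii $r$ and $r''$. Since $\varrho_2(\e\zeta)=1$ on the support of $\chi$, we have $\varrho\tilde\Phi\perp\chi Z_\beta$ in every fibre. Testing with $\varrho^2\tilde\Phi$ produces on the left
\[
\|\e D_y(\varrho\tilde\Phi)\|^2+\langle\LL(\varrho\tilde\Phi),\varrho\tilde\Phi\rangle-\int\big(\e^2|D_y\varrho|^2+|D_\zeta\varrho|^2\big)|\tilde\Phi|^2 .
\]
We have $\e|D_y\varrho|+|D_\zeta\varrho|\leq C\e/(r'-r)$. By \eqref{coercive} and Young's inequality, $\varrho\tilde\Phi$ in $L^2_yH^1_\zeta$ and $\e D_y(\varrho\tilde\Phi)$ in $L^2$ are bounded by $C\mathcal R$. By \eqref{L3},
\[
c_1k=K_0-\ell(\tilde\Phi),\qquad c_1\e\partial_{y_j}k=K_j-\ell(\e\partial_{y_j}\tilde\Phi).
\]
So $k$ and $\e Dk$ are bounded by $C\mathcal R$ in $L^2(B_r^n)$. This proves the claim.

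The coefficients of the linear system do not depend on $y$, so the claim applies to $(\partial^\alpha h,\partial^\alpha\Phi)$. If $\alpha_j\geq1$, then $\partial^\alpha h$ and $\e\partial^\alpha\Phi$ are components of $\partial^{\alpha-e_j}\xi$. Thus \eqref{cacc} holds. Lemma \ref{majorant} extends $\xi$ to $\BB_\kappa$ with $\HH_1$-norm $o(1)$. In particular $h$ is holomorphic and $o(1)$ there.

In the variables $(Y,\zeta)$, equation \eqref{L1} is now an analytic elliptic system for $\Phi$, with principal part $-\Delta+O(|p|)\nabla^2$. By \eqref{small} and the classical theorem, $\Phi(y,\cdot)$ is bounded and holomorphic in a fixed strip for each real $y$. Lemma \ref{cross}(b), applied on unit squares in $\zeta$, gives the joint extension. Lemma \ref{cross}(a) and \eqref{small} give its decay. Since $Du_0(0)$ is invertible, the equation $u_0(\zeta)+\phi(y,\zeta)=0$ has a holomorphic solution $\zeta_0(y)=o(1)$. Then $f^0=h+\e\zeta_0$.
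\end{proof}

\subsection{The mean curvature}

\begin{proposition}\label{meancurv}
On $\BB_\kappa$ we have $f^0-h=O(\e^2)$ and $H=O(\e^2)$.
\end{proposition}

\begin{proof}
All estimates are for $y$ in a complex ball. They therefore pass to $y$-derivatives on a smaller ball. Replace $\Phi$ by $\chi\Phi$, which is defined for all $\zeta\in\R^2$. By Proposition \ref{analytic}, this changes the equations by $O(e^{-c/\e})$, and all $y$-derivatives of $\Phi$ are bounded in $H^2(\R^2)$. Sorting \eqref{L1} by the number of $y$-derivatives that fall on $p$ and $\Phi$ gives
\begin{equation}\label{fibre}
\mathcal F(p,\Phi)+\e\,\mathcal G(p,\Phi)[Dp,D_y\Phi]=O(\e^2)\quad\text{in }L^2(\R^2).
\end{equation}
Here $\mathcal F$ and $\mathcal G$ are polynomial, and $\mathcal G$ is linear in the bracket.

Let $\Pi$ be the orthogonal projection onto the complement of $Z_1,Z_2$, and put
\[
\tilde{\mathcal F}(p,\Phi)=\Big(\Pi\mathcal F(p,\Phi),\ \int\psi\zeta|u_0+\phi|^2\Big).
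\]
Its $\Phi$-differential at $(0,0)$ is $(\Pi\LL,\ell)$, an isomorphism from $H^2$ onto $\Pi L^2\times\R^2$. Hence $\tilde{\mathcal F}(p,\cdot)$ has a unique small zero $\Phi_*(p)$, holomorphic in $p$. For small arguments,
\begin{equation}\label{ift}
\|\Phi-\Phi_*(p)\|_{H^2}\leq C\|\tilde{\mathcal F}(p,\Phi)\| .
\end{equation}
In particular $\Phi=\Phi_*(p)+O(\e)$.

For real $p$, the planar vortex with axis $\{x^\perp=py\}$ is independent of $Y$ in our coordinates. The gauge construction of Proposition \ref{gauge}, carried out in $\R^2$, makes it a small zero of $\tilde{\mathcal F}(p,\cdot)$. So it equals $U_0+\Phi_*(p)$. Write $\mathcal T_{\beta j}(p,\Phi,\e D_y\Phi)=\int T_{\beta j}\,d\zeta$ and $g=I+p^{\mathsf T}p$. The formula for $T$ of a planar vortex gives
\begin{equation}\label{area}
\mathcal T_{\beta j}(p,\Phi_*(p),0)=2\pi\sqrt{\det g}\;g^{jl}p_l^\beta .
\end{equation}
This identity persists for complex $p$.

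Now put $\Phi^\sharp(\zeta)=-\Phi(-\zeta)$, componentwise. The reflection $(Y,\zeta)\mapsto(-Y,-\zeta)$, combined with $u\mapsto-u$, preserves $U_0$, the equations and \eqref{constraints}. It fixes the value of $p$ and reverses the sign of each $y$-derivative. Consequently:
\begin{itemize}
\item $\Phi^\sharp$ satisfies \eqref{fibre} with $-\e$ in place of $\e$;
\item $\Phi_*^\sharp=\Phi_*$, so $\Phi-\Phi^\sharp=O(\e)$;
\item $\mathcal T(p,\Phi,\e D_y\Phi)=\mathcal T(p,\Phi^\sharp,-\e D_y\Phi^\sharp)$.
\end{itemize}
Average the equations for $\Phi$ and $\Phi^\sharp$. The terms containing $\mathcal G$ cancel up to $O(\e^2)$. Hence $\bar\Phi=(\Phi+\Phi^\sharp)/2$ satisfies $\tilde{\mathcal F}(p,\bar\Phi)=O(\e^2)$, and \eqref{ift} gives $\bar\Phi=\Phi_*(p)+O(\e^2)$. Averaging the two expressions for $\mathcal T$ gives
\[
\mathcal T(p,\Phi,\e D_y\Phi)=\mathcal T\big(p,\bar\Phi,\tfrac\e2D_y(\Phi-\Phi^\sharp)\big)+O(\e^2)=\mathcal T(p,\Phi_*(p),0)+O(\e^2).
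\]
The right side of \eqref{conserve} is $O(e^{-c/\e})$. By \eqref{area} we conclude that
\[
\partial_j\big(\sqrt{\det g}\,g^{jl}\partial_lh\big)=O(\e^2).
\]
Finally, $\Phi_*$ vanishes at $\zeta=0$ and $H^2\subset L^\infty$. So $\phi(y,0)=O(\e)$, $\zeta_0=O(\e)$ and $f^0-h=O(\e^2)$. The last display therefore holds for $f^0$, which gives $H=O(\e^2)$.
\end{proof}

\section{Curvature Estimates}\label{curv}

We first remove the graphical hypothesis. The argument is by point-picking, as in \cite[Section 8]{NW}.

\begin{proposition}\label{graphical}
An $\eta$-flat solution is graphical, with $o(1)$ in place of $\eta$.
\end{proposition}

\begin{proof}
Suppose first that $|\II|$ is bounded in $B_7$, independently of $\eta$. By Lemma \ref{micro}(d), the tangent planes of $M$ in $B_6$ are $o(1)$-close to $P_0$. Hence $M\cap\mathcal C_4$ covers $B_4^n$ and is a nonempty disjoint union of graphs with $C^1$ norm $o(1)$. By Lemma \ref{micro}(b), the sheets are at distance much larger than $\e$ from each other, and each carries energy at least $(2\pi-o(1))|B_4^n|$. Flatness leaves room for only one sheet.

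It remains to bound $\II$. We show that $\sup_{M\cap B_8}(8-|x|)|\II|=o(1)$. Otherwise there are $\eta_j$-flat solutions, with $\eta_j\to0$, for which this supremum is at least $c_0>0$. Let it be attained at $x_j$, and put $s_j=c_0/(20|\II(x_j)|)$. Then $\e_j/s_j\to0$ by Lemma \ref{micro}(b).

Dilate $B_{10s_j}(x_j)$ to $B_{10}$. The new nodal sets have $|\II|\leq c_0/10$, with $|\II(0)|=c_0/20$. By Lemma \ref{micro}(a) and (F2), the limit varifold contains $0$ in its support and has density ratios at most one. By the monotonicity formula it is a cone of density one, hence a plane of multiplicity one. After a rotation, the dilated solutions are $o(1)$-flat. They are graphical by the first paragraph. Proposition \ref{analytic} then gives $\II(0)\to0$, a contradiction.
\end{proof}

Call a varifold a \emph{limit} if it arises as in (F2). By a diagonal argument, tangent cones of limits are limits.

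\begin{lemma}\label{cones}
Let $\mathbf C$ be a nonzero limit cone of density less than $2$, invariant under translations along a subspace of dimension at least $n-2$. Then $\mathbf C$ is a plane of multiplicity one.
\end{lemma}

\begin{proof}
Suppose first that $\mathbf C=\mathbf C_1\times\R^{n-1}$ with $\mathbf C_1\subset\R^3$. Then $\mathbf C_1$ has at most three rays, counted with multiplicity. By stationarity it is a line or a triple junction of multiplicity one.

Consider the second case. The unit sphere $S^2\subset\R^3\times\{0\}$ meets $\mathbf C$ transversally in three points. Apply Proposition \ref{graphical} and Lemma \ref{micro}(b) near these points, and (F2) elsewhere. For the approximating solutions, the map $u|_{S^2}:S^2\to\C$ then has exactly three zeros, all nondegenerate. This is impossible, since the signed count of the zeros vanishes.

Now let $\mathbf C=\mathbf C_2\times\R^{n-2}$ with $\mathbf C_2\subset\R^4$. Tangent cones at points off $\{0\}\times\R^{n-2}$ have density less than $2$ and are of the first type, so they are planes. By Allard's theorem the link of $\mathbf C_2$ is a disjoint union of great circles. The density bound allows only one.
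\end{proof}

\begin{proposition}\label{scale}
Given $n,\delta,\eta$, there are $\tau_0,\e_0,s_0>0$ such that every solution as in Theorem \ref{main} becomes $\eta$-flat after a rotation and the dilation $(u(sx),sA(sx))$, for some $s\in[s_0,1/10]$.
\end{proposition}

\begin{proof}
Otherwise take counterexamples with $\tau_0,\e_0,s_0\to0$. By (F2) they have a limit $V$ with $0$ in its support and $\|V\|(B_1)<2|B_1^n|$. It suffices to show that some tangent cone of $V$ at $0$ is a plane of multiplicity one. Indeed, one fixed $s$ then works for all late members of the subsequence.

For $n\leq2$ this follows from Lemma \ref{cones}. Under the first alternative of \eqref{extra}, the density of $V$ at $0$ is one. Under the second, $V$ is supported in a plane through $0$. By the constancy theorem it has constant integer multiplicity, which must be one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entire}]
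The energy ratio of such an entire solution is monotone \cite[Section 4]{DHP}. Hence a blow-down is a limit cone of density less than $2$. By Lemma \ref{cones} its density is at most one, and (F3) applies.
\end{proof}

\section{Regularity of Level Sets}\label{levels}

Let the solution be $\eta$-flat and graphical, and let $(u',A')$ be its representative from Proposition \ref{gauge}. We use the coordinates $(y,z)$ with $x^\perp=h(y)+z$. In them $A'=\e^{-1}(A_0+\omega)(y,z/\e)$, componentwise.

By Lemmas \ref{vacuum} and \ref{micro}, $S\leq Ce^{-9|z|/(5\e)}$ for $|y|,|z|\leq1$. Since $S$ is a polynomial in $p$, $\Phi$ and $\nabla\Phi$, it is bounded and holomorphic in $y$. By Lemma \ref{cross}(a) we can fix $r_0>0$ such that Proposition \ref{analytic} applies for $y\in\BB_{2r_0}$, and
\begin{equation}\label{Sdecay}
|S(y,z)|\leq Ce^{-7|z|/(4\e)}\qquad\text{for }y\in\BB_{2r_0},\ z\in B_{r_0}^2 .
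\end{equation}
Put $\Omega=\{|y|<r_0,\ |z|<r_0\}$. From now on $\kappa\ll r_0$. For real $z_0$ with $|z_0|<\kappa$ define the complex domain
\[
\PP(z_0)=\{y\in\BB_\kappa,\ |z-z_0|<\kappa(\e+|z_0|)\}.
\]

Let $b$ be a cutoff in $B^n_{r_0}$ equal to one on $B^n_{r_0/2}$. For small complex $y$ we use the contour
\[
\Gamma_y=\{s+i\,b(s)\Im y:\ s\in B_{r_0}^n\}.
\]
For $y'\in\Gamma_y$, the vector $a=y-y'$ satisfies $|\Im a|\leq|\Re a|/10$. For points $x,x'$ put $Q=(x-x')^2$. The integrands below are holomorphic in $(x,y')$ wherever $\Re Q>0$. If $\Re Q>0$ along the contour, then by Cauchy's theorem the integral in $y'$ does not change when $\Gamma_y$ is replaced by a nearby contour with the same boundary. The integral is therefore holomorphic in $x$. For real $y$ it is the original integral.

\subsection{Estimates for the gauge function}
Let $\nabla G_0(x)=c_nx/|x|^{n+2}$ be the gradient of the fundamental solution of $\Delta$, and put
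\[
w(x)=c_n\int_\Omega\frac{A'(x')[x-x']}{|x-x'|^{n+2}}\,dx' .
\]
Then $\Delta w=\Div A'$ in $\Omega$. Thus $(\hat u,\hat A)=(e^{-\imath w}u',A'-dw)$ is in Coulomb gauge.

\begin{lemma}\label{phase}
For each $z\in B_{r_0}^2$, the function $w(\cdot,z)$ is holomorphic and $o(1)$ on $\BB_\kappa$. The function $\hat u$ is bounded and holomorphic on every $\PP(z_0)$, and equals $u_0(z/\e)+o(1)$ at real points. There is $R(n)$ such that, if $|z_0|\geq R\e$, then on $\PP(z_0)$
\[
\sigma=O(e^{-c|z_0|/\e}),\qquad\arg\hat u=\theta(z)+o(1).
\]
\end{lemma}

\begin{proof}
Integrate over $y'\in\Gamma_y$ and $z'\in B^2_{r_0}$, and put $d=|z-z'|$. Since $h=o(1)$ on the complex ball,
\[
Q=Q_0(1+o(1)),\qquad Q_0=a^2+d^2,\qquad\Re Q_0\geq\tfrac12(|a|^2+d^2).
\]
In the coordinates at $x'$, the vector $x-x'$ has components $(a,\ z-z'+o(|a|^2))$.

The form $A_0^\e=a_0(|z'|/\e)\,d\theta$ has norm at most $1/|z'|$ and annihilates $z'$. Hence
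\[
A_0^\e(z')[z-z']=A_0^\e(z')[z],\qquad\big|A_0^\e(z')[z-z']\big|\leq\frac{\min(|z|,d)}{|z'|}.
\]
This expression is odd under reflection of $z'$ in the line $\R z$, while $Q_0$ is even. So the leading term $A_0^\e(z')[z-z']\,Q_0^{-(n+2)/2}$ integrates to zero. The rest of the integrand is at most $o(1)$ times
\[
\frac{\min(|z|,d)+|a|^2}{|z'|\,(|a|+d)^{n+2}}+\frac{e^{-c|z'|/\e}}{\e\,(|a|+d)^{n+1}} .
\]
Integrating in $y'$ bounds this by a constant times
\[
\frac{\min(|z|,d)}{|z'|\,d^2}+\frac{1+|\log d|}{|z'|}+\frac{e^{-c|z'|/\e}}{\e\,d}.
\]
Each term has bounded integral over $B^2_{r_0}$; for the first and the last this follows by scaling. This proves the assertion on $w$.

Thus $\hat u=e^{-\imath w}(u_0+\phi)$ is bounded and holomorphic in $y$ for real $z$. For $|z|\geq\e$ the same holds for $\sigma$ and for $\arg\hat u-\theta$, and the latter is $o(1)$.

Next we take $y$ real and extend in $z$. If $|z_0|\leq R\e$, then $\e A'$ is bounded and analytic at scale $\e$. The equation $\Delta w=\Div A'$ gives the same for $w$, and hence for $\hat u$. If $|z_0|\geq R\e$ with $R$ large, Lemma \ref{vacuum} shows that $\sigma$ and $|z_0|q$ are holomorphic and $O(e^{-c|z_0|/\e})$ on a complex ball of radius $\kappa|z_0|$. The Coulomb condition gives $\Delta\arg\hat u=\Div q$. Hence $\arg\hat u$ also extends boundedly at scale $|z_0|$.

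In both cases Lemma \ref{cross}(b), applied after dilating $z-z_0$ by $\e+|z_0|$, gives the joint extension. Lemma \ref{cross}(a) transfers the smallness from real to complex points.
\end{proof}

\subsection{Sharp decay of the modulus}
Let $X(y)=(y,h(y))$. The Gram--Schmidt process gives a holomorphic orthonormal normal frame $\nu_\beta=(0,e_\beta)+o(1)$ along $X$. A point of $\PP(z_0)$ with $|z_0|\geq\e$ has Fermi coordinates
\[
x=X(\hat y)+\hat z^\beta\nu_\beta(\hat y),\qquad(\hat y,\hat z)=(y,z)+o(|z_0|).
\]
Put $\rho=\sqrt{\hat z^2}$. At real points this is the distance to the graph of $h$.

\begin{lemma}\label{modulus}
There is $R(n)$ such that, if $R\e\leq|z_0|<\kappa$, then $v\neq0$ on $\PP(z_0)$, and there
\[
\log v=-\frac\rho\e-\frac12\log\frac{|z_0|}\e+O(1).
\]
\end{lemma}

\begin{proof}
Let $G(|x|)$ be the fundamental solution of $-\Delta+1$ in $\R^{n+2}$. It is positive and has integral one. For $|s|\geq1$ and $|\arg s|\leq\pi/4$, Bessel asymptotics give $|G(s)|\leq C|s|^{-(n+1)/2}e^{-\Re s}$. For real $s\geq1$ the reverse bound also holds. Define
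\[
v_1(x)=\e^{-n-2}\int_{\Omega\cap\{|z'|\leq\frac34|z_0|\}}G\big(\sqrt Q/\e\big)\,S(x')\,dx',\qquad \mathcal E=\Big(\frac{|z_0|}\e\Big)^{-1/2}e^{-\rho/\e}.
\]

\smallskip\noindent\textbf{Claim 1.} The function $v_1$ is holomorphic on $\PP(z_0)$ and $|v_1|\leq C|\mathcal E|$. At real points $v_1\geq c\,\mathcal E$.

We use the contour $\Gamma_{\hat y}$ and put $a=\hat y-y'$. Then
\[
x-x'=\big(X(\hat y)-X(y')\big)+\hat z^\beta\nu_\beta(\hat y)-(0,z').
\]
Since $\nu_\beta(\hat y)\cdot(X(\hat y)-X(y'))=o(|a|^2)$, we get
\begin{equation}\label{Qexp}
Q=\rho'^2+a^2(1+o(1))+o\big((|z_0|+|a|)|z'|\big),\qquad\rho'=\sqrt{(\hat z-z')^2}.
\end{equation}
For small $\kappa$ and $|z'|\leq\frac34|z_0|$, the number $\rho'$ has small argument and modulus comparable to $|z_0|$. Differentiating along the segment from $0$ to $z'$ gives $|\rho'-\rho|\leq\frac98|z'|$. Also $|\arg a^2|\leq\frac14$. It follows that $|Q|$ is comparable to $(|z_0|+|a|)^2$, and that the last term of \eqref{Qexp} changes $\sqrt Q$ by $o(|z'|)$. Using $\sqrt{\rho'^2+\mu}-\rho'=\mu/(\sqrt{\rho'^2+\mu}+\rho')$, we obtain
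\[
\Re\sqrt Q\geq\Re\rho-\frac54|z'|+\frac{c|a|^2}{|z_0|+|a|}.
\]
Together with \eqref{Sdecay} this gives
\[
|v_1|\leq\frac{Ce^{-\Re\rho/\e}}{\e^{n+2}}\Big(\frac{|z_0|}\e\Big)^{-\frac{n+1}2}\int_{\R^2}e^{-\frac{|z'|}{2\e}}dz'\int_{\R^n}e^{-\frac{c|s|^2}{\e(|z_0|+|s|)}}ds\leq C|\mathcal E|,
\]
because the two integrals are $O(\e^2)$ and $O((\e|z_0|)^{n/2})$.

For real $x$ the integrand is nonnegative. On $\{|z'|\leq\e,\ |a|^2\leq\e|z_0|\}$ we have $S\geq v^2\geq c$, and $\sqrt Q\leq\rho+C\e$ by \eqref{Qexp}. Integrating over this set gives the lower bound.

\smallskip\noindent\textbf{Claim 2.} On a smaller $\PP(z_0)$ we have $|v-v_1|\leq Ce^{-5|z_0|/(4\e)}$.

By \eqref{veq}, $v$ differs from the potential of $S$ over all of $\Omega$ by a bounded solution of $\e^2\Delta v_2=v_2$ in $\Omega$. By the maximum principle $|v_2|\leq Ce^{-c/\e}$ near the centre of $\Omega$. This is at most $Ce^{-2|z_0|/\e}$ if $\kappa$ is small. By \eqref{Sdecay}, the potential over $\{|z'|>\frac34|z_0|\}$ is at most $Ce^{-21|z_0|/(16\e)}$. Hence $|v-v_1|\leq Ce^{-21|z_0|/(16\e)}$ at real points. By Lemma \ref{phase} and Claim 1, $v-v_1$ is bounded and holomorphic on $\PP(z_0)$. Lemma \ref{cross}(a) with $\lambda=20/21$ proves the claim.

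\smallskip
We may assume that $\Re\rho\leq\frac98|z_0|$ on $\PP(z_0)$. By the two claims, $v/\mathcal E$ is bounded and holomorphic there. If $R$ is large, it is at least $c$ at real points. By Cauchy's estimates it has a bounded logarithm on a smaller $\PP(z_0)$.
\end{proof}

\subsection{A linearising change of the target}
Put $m(s)=-s^{-1}\log(1-s)$, with $m(0)=1$. The map $t\mapsto m(|t|^2)t$ is a radial diffeomorphism of the open unit disc onto $\R^2$. Hence
\[
\Xi=\e\,m(|\hat u|^2)\,\hat u
\]
has the same level sets as $\hat u$. Unlike $\hat u$, it does not degenerate away from the nodal set.

\begin{lemma}\label{Xi}
For every real $|z_0|<\kappa$, the map $\Xi$ is holomorphic on $\PP(z_0)$, with $|\Xi|\leq C(\e+|z_0|)$. At real points with $|y|,|z|<\kappa$ we have $|\hat u|<1$ and
\begin{equation}\label{monotone}
\langle D_z\Xi\,e,e\rangle\geq c|e|^2\qquad\text{for all }e\in\R^2 .
\end{equation}
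\end{lemma}

\begin{proof}
For $|z_0|\geq R\e$, Lemmas \ref{phase} and \ref{modulus} give, on $\PP(z_0)$,
\[
\Xi=-\e(\log v)\,e^{-\sigma}e^{\imath\arg\hat u}=z+O\big(\e\log(|z_0|/\e)\big)+o(|z_0|).
\]
By Cauchy's estimate, $|D_z\Xi(y,z_0)-I|\leq\frac12$ once $|z_0|\geq R_1\e$, for some $R_1(n)\geq R$.

For $|z_0|\leq R_1\e$, Lemmas \ref{phase} and \ref{cross}(a) give $\Xi=\e\,\Xi_0(z/\e)+o(\e)$ on $\PP(z_0)$, after decreasing $\kappa$. Here $\Xi_0=m(|u_0|^2)u_0$. This map is radial and its modulus has positive radial derivative. So $D\Xi_0$ is symmetric and uniformly positive definite on $B^2_{R_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\eta$ so small that Proposition \ref{graphical} makes all the preceding results applicable. By Proposition \ref{scale} we may assume that the solution is $\eta$-flat. The dilation changes $\e$ and $\Lambda$ by bounded factors. The radius $r$ below may be chosen freely under a fixed bound, so the result scales back uniformly.

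Since $|u(0)|\leq1-\delta$, estimate \eqref{small} gives $|h(0)|\leq C_\delta\e$. Also $|Dh|\leq\frac1{10}$. For small $r$ and then small $\e_0$, the nodal graph over $B_r^n$ lies in $\mathcal C_r$, and
\[
\{|y|<r,\ |z|<r/2\}\subset\mathcal C_r\subset\{|y|<r,\ |z|<2r\}.
\]
Part (i) follows from Propositions \ref{analytic} and \ref{meancurv}.

For (ii), write $u=e^{\imath\vartheta}\hat u$ on $\Omega$. Both representatives are in Coulomb gauge, so $\vartheta$ is harmonic. Moreover $d(\vartheta-w)=A-A'$, and $|A'|\leq C/|z|$. Since $w$ is bounded near $0$, the Poincar\'e inequality bounds $\vartheta$ modulo constants in $L^1$ of a fixed ball, by $C(1+\Lambda)$. A constant phase only permutes the levels, so we may assume $\vartheta(0)=0$. Then $\vartheta$ is holomorphic and bounded by $C(\Lambda)$ on a fixed complex ball.

Put $\Xi_u=\e\,m(|u|^2)u=e^{\imath\vartheta}\Xi$. It satisfies the holomorphic bounds of Lemma \ref{Xi}, with constants depending on $\Lambda$. At real points with $|y|,|z|\leq r_1$, and for $\e\leq r_1$, we have $|D_z\Xi_u-D_z\Xi|\leq C(\Lambda)r_1$. Fix $r_1$ so small that \eqref{monotone} holds there for $\Xi_u$, with $c/2$ in place of $c$. Integrating along segments gives
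\begin{equation}\label{inj}
\langle\Xi_u(y,z)-\Xi_u(y,z'),z-z'\rangle\geq\tfrac c2|z-z'|^2 .
\end{equation}
Thus $\Xi_u(y,\cdot)$ and $u(y,\cdot)$ are diffeomorphisms of $B^2_{r_1}$ onto their images.

Take $r\leq r_1/4$. Since $|\Xi_u(y,0)|\leq C\e$, inequality \eqref{inj} shows that $\Xi_u(y,B^2_{r/2})$ contains the disc of radius $cr/8$ about $0$. We also have
\begin{equation}\label{target}
\e\,m(|t|^2)|t|\leq C\e\big(1+|\log(1-|t|)|\big).
\end{equation}
Hence every $t$ with $|t|\leq1-e^{-1/(C\e)}$ is attained in each fibre of $\mathcal C_r$, if $C$ is large.

Finally let $(y_0,z_0)$ be any point of $\mathcal C_r$. Put $t=u(y_0,z_0)$ and $d=\e+|z_0|$. The map
\[
(y,\zeta)\mapsto d^{-1}\,\Xi_u(y,z_0+d\zeta)
\]
is holomorphic and bounded on a fixed polydisc about $(y_0,0)$. Its $\zeta$-differential at the centre has bounded inverse. None of these bounds depends on $\e$, $t$ or $r$.

The holomorphic implicit function theorem gives $r_2>0$ and a holomorphic solution $z^t(y)$ of $\Xi_u(y,z)=\Xi_u(y_0,z_0)$ for $|y-y_0|<r_2$, with $|z^t-z_0|\leq\kappa d$. By uniqueness it is real for real $y$. By \eqref{inj} it is the only solution in $B^2_{r_1}$. Take $r\leq r_2/3$ and set $f^t=h+z^t$. This function is bounded and holomorphic on $\BB_{2r}$, and $|f^t-f^0|\leq Cd$. By \eqref{inj} and \eqref{target}, $d\leq C\e(1+|\log(1-|t|)|)$. This completes the proof.\qed

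\section{Sharpness of the hypotheses}\label{examples}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) Pull back to $\R^{n+2}$ the degree-two vortex with zeros at $0$ and $\e e_1$ \cite{JT}. Then $u(0)=0$, $\mathcal D<4\pi$ and $\int_{B_1}\dist(x,P_0)^2e_\e=O(\e^2)$. The nodal set consists of two planes at distance $\e$.

(b) We use a symmetric construction, in the spirit of the saddle solutions of \cite{LMWW}. Write $x=(x_1,x_2,s,x_3)\in\R^2\times\R^2\times\R\times\R^{n-3}$. Consider pairs that are invariant under $O(2)\times O(2)$ acting on $(x_1,x_2)$, and under the two involutions
\[
x_1\leftrightarrow x_2\ \text{ with }(u,A)\mapsto(-\bar u,-A),\qquad s\mapsto-s\ \text{ with }(u,A)\mapsto(\bar u,-A).
\]
A continuous invariant $u$ vanishes on the cone $\Sigma=\{|x_1|=|x_2|,\ s=0\}$. The link of its three-dimensional factor is the Clifford torus, so $\Sigma$ has density $\pi/2$.

The map $\pi_\Sigma(x)=((|x_1|-|x_2|)/\sqrt2,\ s)$ is a Riemannian submersion almost everywhere. The pullback of $U_0$ by $\pi_\Sigma/\e$ is invariant. By the coarea formula it has $\mathcal D=\pi^2+o(1)$.

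Minimise $E_\e(B_1)$ among invariant pairs, without boundary conditions. Truncating to $|u|\leq1$ and passing to the Coulomb--Neumann gauge preserve the class and do not increase the energy. The direct method therefore gives a minimiser. Averaging variations over the symmetry group shows that it is a weak solution. It is smooth in the interior by \cite[Appendix]{PS}. It has $\mathcal D\leq\pi^2+o(1)$ and vanishes on $\Sigma$. Since $\Sigma$ spans a space of dimension $n+1$, it lies in no $n$-dimensional $C^1$ submanifold near $0$.

(c) Apply the harmonic gauge transformation $e^{\imath y_1/\e}$ to the planar vortex with axis $P_0$. The Coulomb condition is preserved. The level $\{u=\frac12\}$ becomes the helix $x^\perp=c\,\e\,e^{-\imath y_1/\e}$, whose second derivatives have size $c/\e$.
\end{proof}

\appendix
\section{Holomorphic Extension}\label{app}

\begin{proof}[Proof of Lemma \ref{cross}]
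For (a), restrict $F$ to the complex line through $\Re x$ in the direction $\Im x$, and apply the two-constants theorem in a half-disc. The harmonic measure of the diameter, seen from $x$, tends to one as $x\to0$.

Part (b) is Bernstein's theorem on separate analyticity. Expand $F$ in products of normalised Legendre polynomials, with coefficients $c_{\alpha\alpha'}$. The two hypotheses give $|c_{\alpha\alpha'}|\leq Ce^{-c|\alpha|}$ and $|c_{\alpha\alpha'}|\leq Ce^{-c|\alpha'|}$. Hence $|c_{\alpha\alpha'}|\leq Ce^{-c(|\alpha|+|\alpha'|)/2}$, and the series converges on a fixed complex neighbourhood of the cube.
\end{proof}

\begin{proof}[Proof of Lemma \ref{majorant}]
Fix an integer $s>m/2$. The Gagliardo--Nirenberg inequalities and the algebra property of $H^s$ hold for Hilbert-valued functions, with constants independent of the target. For $1\leq k\leq s$, the chain rule and Gagliardo--Nirenberg give $\|D^k\NN(\xi)\|_{0,r}\leq C\delta\|\xi\|_{k,r}$. Then \eqref{cacc} gives
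\[
\|\xi\|_{k,r}\leq C\delta\|\xi\|_{k,r'}+\frac C{r'-r}\|\xi\|_{k-1,r'} .
\]
For small $\delta$, the standard iteration over $r$ removes the first term on the right. Induction on $k$ gives $\|\xi\|_{s,3/2}\leq C\sup\|\xi\|$.

Now put
\[
\mu_\alpha=\sup_{1\leq r<3/2}\frac{(3/2-r)^{|\alpha|}}{\alpha!}\|\partial^\alpha\xi\|_{s,r}.
\]
These numbers are finite because $\xi$ is smooth, and $\mu_0\leq C\sup\|\xi\|$. Applying \eqref{cacc} to $\alpha+\alpha'$ for $|\alpha'|\leq s$ gives its analogue in the norms $\|\cdot\|_{s,r}$. Choose $r'=r+(3/2-r)/(|\alpha|+1)$, and $j$ with $\alpha_j\geq|\alpha|/m$. Then $(3/2-r)^{|\alpha|}\leq e\,(3/2-r')^{|\alpha|}$ and $|\alpha|+1\leq2m\alpha_j$. By the Leibniz rule and the algebra property, for $|\alpha|\geq1$,
\[
\mu_\alpha\leq C\mu_{\alpha-e_j}+C\delta\mu_\alpha+\sum_{k\geq2}C^k\sum_{\alpha^1+\dots+\alpha^k=\alpha}\mu_{\alpha^1}\cdots\mu_{\alpha^k}.
\]
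For any $J$, the polynomial $\mu(\tau)=\sum_{|\alpha|\leq J}\mu_\alpha\tau^{|\alpha|}$ therefore satisfies
\[
\mu(\tau)\leq\mu_0+C(\tau+\delta)\mu(\tau)+\sum_{k\geq2}\big(C\mu(\tau)\big)^k .
\]
Since $\mu(0)=\mu_0\leq C\delta$, continuity in $\tau$ gives $\mu(\tau)\leq2\mu_0$ for $0\leq\tau\leq\tau_1$, with $\tau_1>0$ independent of $J$. By Sobolev embedding,
\[
\sup_{B_1^m}\|\partial^\alpha\xi\|_{\HH_1}\leq C\mu_0\,\alpha!\,(2/\tau_1)^{|\alpha|}.
\]
The Taylor series of $\xi$ at $0$ gives the extension.
\end{proof}

\end{document}
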